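\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jD}{\langle D\rangle}
\DeclareMathOperator{\SI}{SI}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Elastic limit of Coulomb particle dynamics]
{Elastic limit of Coulomb particle dynamics on multidimensional lattices}
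\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the macroscopic motion of a crystal of $N$ point charges in a
neutralising background when the inverse plasma frequency $\varepsilon$ is
comparable to the particle distance $N^{-1/d}$. For
$\varepsilon N^{1/d}\to\infty$, Newton's equations are known to converge to
the incompressible Euler equation, and Rosenzweig conjectured that this
condition is optimal. First, we bound the difference between the discrete and
the continuous Coulomb force on a deformed lattice at all wavelengths. We then
show that, at the critical scaling, the particles follow incompressible
nonlinear elastodynamics with a stored energy given by the Epstein zeta
function. This holds for analytic data on a time interval independent of $N$,
for every lattice in every dimension $d\ge2$, with no cutoff and no stability
assumption. Finally, we prove the conjecture in all dimensions $d\ge 2$ by
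exhibiting a shear flow for which the Euler limit holds if and only if
$\varepsilon N^{1/d}\to\infty$. In three dimensions, the underlying crystal is
the body-centred cubic Wigner lattice.
\end{abstract}

\keywords{Supercritical mean-field limit, Wigner crystal, Cauchy--Born rule,
lattice sums, Epstein zeta function}

\maketitle

\section{Introduction}

Equal charges in a neutralising background are among the basic models of
matter. They describe ions in traps and in the interior of dense stars, as well
as the electron gas at low density \cite{DubinONeil,Wigner}. The Coulomb force
acts on such a system in two ways. Its long range suppresses variations of the
density, so that the medium is nearly incompressible. Its singularity makes the
energy sensitive to the arrangement of neighbouring particles, so that the
medium can crystallise and resist shear \cite{Fuchs,BonsallMaradudin}. The
second effect is lost when the sum over particles is replaced by an integral.
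One would therefore like to know when this replacement is legitimate, and which
continuum theory takes over when it is not.

The mathematical setting for this question is Newton's law for $N$ particles on
the torus $\T^d=\R^d/\Z^d$,
\begin{equation}\label{eq:newton}
 \ddot x_i=-\frac1{\varepsilon^2N}\sum_{j\ne i}\nabla g(x_i-x_j),
 \qquad -\Delta g=\delta_0-1,
\end{equation}
where $1/\varepsilon$ is the plasma frequency. The joint limit $N\to\infty$,
$\varepsilon\to0$ is known as the supercritical mean-field limit. Its outcome
depends on the ratio
\begin{equation}\label{eq:lambda}
 \lambda_h=\frac{h^2}{\varepsilon^2},\qquad h=N^{-1/d}.
\end{equation}

The main tool for studying \eqref{eq:newton} has been the modulated energy,
which applies to monokinetic data. Brenier used it for the limit
$\varepsilon\to0$ in the Vlasov--Poisson equation \cite{Brenier}, and Duerinckx
and Serfaty for the limit $N\to\infty$ at fixed $\varepsilon$
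\cite[Appendix]{Serfaty}. Han-Kwan and Iacobelli combined the two limits and
derived the incompressible Euler equation if $\varepsilon$ decreases slowly
enough \cite{HanKwanIacobelli}. Rosenzweig extended the range to
$\lambda_h\to0$ and conjectured that, beyond it, the Euler equation in general
no longer describes the limit \cite{Rosenzweig}, see also
\cite[Section~1.2]{RosenzweigSerfaty}. Rosenzweig and Serfaty generalised the
convergence result to confined Riesz gases \cite{RosenzweigSerfaty}. They also
showed that the scaling is optimal for their method, as there are stationary
solutions whose modulated energy does not vanish beyond the threshold. These
solutions, however, still converge to a fluid at rest. They demonstrate an
actual failure of the limit for the exactly solvable case $d=1$, and they ask
which effective equation holds when $\varepsilon\le N^{-1/d}$
\cite[Section~1.3]{RosenzweigSerfaty}. A recent overview is given in
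\cite{RosenzweigSurvey}.

A second line of research derives elasticity from lattice models through the
Cauchy--Born rule \cite{BlancLeBrisLions}. Dynamical results are due to E and
Ming \cite{EMing}, Ortner and Theil \cite{OrtnerTheil}, and Braun \cite{Braun}.
They resolve the discreteness of the system, but they require a stable lattice
and an interaction of finite range or sufficiently fast decay. For the Coulomb
potential, the lattice sums that define the elastic constants diverge. Sums of
this kind can be treated by the singular Euler--Maclaurin expansion of Buchheit
and Ke\ss ler \cite{BuchheitKessler}, which expresses the difference between sum
and integral through the Epstein zeta function. It has been applied to
nonlinear forces in ion chains in \cite{BuchheitEtAl}.

None of these results covers the dynamics \eqref{eq:newton} at
$\lambda_h\approx1$. There, the error term of the modulated energy method is of
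order one. An expansion of the force for a given smooth deformation is not
sufficient either, because perturbations on the lattice scale may grow at a rate
of order $1/h$.

In this paper, we answer the question of Rosenzweig and Serfaty for crystalline
Coulomb data on the torus, and we prove Rosenzweig's conjecture, both in every
dimension $d\ge2$. Let the particles start on a lattice $h\Lambda$ with an
analytic, divergence-free velocity. If $\lambda_h\to\lambda<\infty$, we show
that they follow, on a time interval independent of $N$, a solution of
\begin{equation}\label{eq:elastic}
 \partial_t^2X+F^{-\top}\nabla P=\lambda\dv DW(F),
 \qquad F=\nabla X,\quad \det F=1.
\end{equation}
Here, $P$ is a pressure and $W(F)$ is the Madelung energy of the lattice
$F\Lambda$. For $\lambda=0$, this is the Euler equation in Lagrangian form. For
$\lambda>0$, it describes an incompressible elastic solid, and the limit depends
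on the lattice. If $\lambda_h\to\infty$, we show that a shear flow can come to a
macroscopic standstill, although it is a stationary solution of the Euler
equation.

Three classical ideas enter the proof. As in the work of Caflisch and Lowengrub
on vortex sheets \cite{CaflischLowengrub}, analyticity is used to control a
possibly unstable system of point singularities. As in the work of Grenier
\cite{Grenier}, plasma oscillations are removed in an analytic setting by an
explicit group of isometries. The fixed point argument in weighted Wiener
algebras is of the type used by Duchon and Robert \cite{DuchonRobert}.

The paper is organised in the following way. Section~\ref{sec:prelim} collects
the tools that we need on lattices, the heat kernel, and analytic functions. In
Section~\ref{sec:force}, we expand the Coulomb force on a deformed lattice. We
derive the elastic limit in Section~\ref{sec:elastic}, with
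Theorem~\ref{thm:elastic} as the main result. In Section~\ref{sec:shear}, we turn
to shear flows and prove the conjecture in Theorem~\ref{thm:optimal}.
Section~\ref{sec:conclusions} contains our conclusions, and the lattice sums
needed for the shear flows are evaluated in Appendix~\ref{app:sums}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $d\ge2$. Vectors and matrices carry the Euclidean norm, and symbols
of linear and multilinear operators carry the operator norm. We write
$(\nabla\phi)_{ij}=\partial_j\phi_i$ and take the divergence of a matrix row by
row. The Fourier transform is
$\hat f(\xi)=\int e^{-2\pi i\xi\cdot z}f(z)\dd z$, and the Fourier coefficients
of a function on $\T^d$ are denoted by $\hat f_k$, $k\in\Z^d$.

\subsection{Lattices}

\begin{definition}[Lattices and admissible spacings]
By $\Lambda\subseteq\R^d$ we always denote a lattice of covolume one. Its dual
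lattice is $\Lambda^*$, and $q_\Lambda$ is the length of a shortest nonzero
vector of $\Lambda^*$. We call $h\in(0,1]$ admissible if
$\Z^d\subseteq h\Lambda$. In this case, the set of sites
$\Lambda_h=h\Lambda/\Z^d\subseteq\T^d$ has $N=h^{-d}$ elements.
\end{definition}

\begin{notation}[Sum-integral]
For a Schwartz function $f$, we use the sum-integral of \cite{BuchheitKessler},
\begin{equation}\label{eq:poisson}
 \SI_z f(z)=\sum_{z\in\Lambda}f(z)-\int_{\R^d}f(z)\dd z
 =\sum_{q\in\Lambda^*\setminus\{0\}}\hat f(q).
\end{equation}
The second equality is the Poisson summation formula.
\end{notation}

\subsection{The heat kernel}

Let $p_\tau(z)=(4\pi\tau)^{-d/2}e^{-|z|^2/(4\tau)}$. As in Ewald's method
\cite{Ewald}, we represent the periodic Coulomb force as
\begin{equation}\label{eq:heat}
 \nabla g(x)=\int_0^\infty\sum_{j\in\Z^d}\nabla p_\tau(x+j)\dd\tau,
 \qquad x\notin\Z^d .
\end{equation}
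The integral also converges absolutely in $L^1(\T^d)$, since the norm of the
integrand is $O(\tau^{-1/2})$ and decays exponentially as $\tau\to\infty$.

\begin{lemma}\label{lem:gauss}
For $l\ge1$, unit vectors $v_1,\dots,v_l\in\mathbb C^d$, and $z\in\R^d$,
\[
 \big|\nabla^lp_1(z)[v_1,\dots,v_l]\big|
 \le l!\,(8e)^l(1+|z|)^{-l}e^{-|z|^2/8}.
\]
\end{lemma}

\begin{proof}
If $w\in\mathbb C^d$ and $|w|\le(1+|z|)/8$, then
\[
 \operatorname{Re}\sum_i(z_i+w_i)^2\ge|z|^2-2|z||w|-|w|^2\ge|z|^2/2-1,
\]
and hence $|p_1(z+w)|\le e^{-|z|^2/8}$. We apply Cauchy's estimate to
$p_1(z+\sum_j\zeta_jv_j)$ on the polydisc of radius $(1+|z|)/(8l)$ and use
$l^l\le e^ll!$.
\end{proof}

\subsection{Analytic functions}

We set $\langle k\rangle=1+|k|$ and denote the associated Fourier multiplier by
$\jD$. For a function on $\T^d$ and $\rho\ge0$, let
\[
 |f|_\rho=\sum_ke^{\rho\langle k\rangle}|\hat f_k|.
\]
A function is real analytic if and only if $|f|_\rho<\infty$ for some $\rho>0$.

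\begin{definition}[Norms with shrinking radius]
Let $\sigma,\gamma>0$ and $T=\sigma/(2\gamma)$. For $\rho\in[\sigma,2\sigma]$ and
a function $f$ on $[0,T]\times\T^d$ whose Fourier coefficients are continuous in
time, we set
\begin{align*}
 \|f\|_\rho&=\sum_k\sup_{t\le T}e^{(\rho-\gamma t)\langle k\rangle}|\hat f_k(t)|,\\
 [f]_\rho&=\sum_k\sup_{t\le T}e^{(\rho-\gamma t)\langle k\rangle}
 \int_0^t|\hat f_k(s)|\dd s .
\end{align*}
\end{definition}

The functions with $\|f\|_\rho<\infty$ form a Banach space. As
$\rho-\gamma t\ge\sigma/2$, they are analytic in space, and all their spatial
derivatives are continuous in time. Given $n$-linear maps $m(k)$, indexed by
$k=(k_1,\dots,k_n)\in(\Z^d)^n$, we write
\[
 m(D)[f_1,\dots,f_n](a)=\sum_km(k)\big[\hat f_{1,k_1},\dots,\hat f_{n,k_n}\big]
 e^{2\pi i(k_1+\dots+k_n)\cdot a}.
\]

\begin{lemma}\label{lem:norms}
The following estimates hold.
\begin{enumerate}
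\item[(i)] $\|f_1f_2\|_\rho\le\|f_1\|_\rho\|f_2\|_\rho$ and
$[f_1f_2]_\rho\le\|f_1\|_\rho[f_2]_\rho$.
\item[(ii)] If $|m(k)|\le\langle k_1\rangle+\dots+\langle k_n\rangle$, then
\[
 \big[m(D)[f_1,\dots,f_n]\big]_\rho\le\gamma^{-1}\|f_1\|_\rho\cdots\|f_n\|_\rho .
\]
In particular, $[\jD f]_\rho\le\gamma^{-1}\|f\|_\rho$.
\item[(iii)] If $B(t)$ is a Fourier multiplier whose symbol is continuous in $t$
and of norm at most one, then
$\big\|\int_0^tB(t-s)f(s)\dd s\big\|_\rho\le[f]_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $\langle k\rangle$ is subadditive and the weights decrease
in time. Part (iii) is immediate from the definition. For (ii), let
$\kappa=\sum_j\langle k_j\rangle$. Then $\langle k_1+\dots+k_n\rangle\le\kappa$,
and the claim follows by summing over $k$ with the help of
\[
 e^{(\rho-\gamma t)\kappa}\int_0^t\kappa\,e^{-(\rho-\gamma s)\kappa}\dd s
 \le\gamma^{-1}.\qedhere
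\]
\end{proof}

\section{Expansion of the Coulomb force on deformed lattices}\label{sec:force}

In this section, we compare the force exerted by a deformed lattice with the
force exerted by the equally deformed continuum. All constants depend only on
$\Lambda$.

\begin{definition}[Discrete and continuous fields]\label{def:fields}
A displacement is a real analytic map $\phi:\T^d\to\R^d$ with
$|\nabla\phi|\le1/2$. Then $X(a)=a+\phi(a)$ is a diffeomorphism of $\T^d$. For
admissible $h$ and all $a\in\T^d$, we set
\begin{align*}
 E_h[\phi](a)&=h^d\sum_{y\in\Lambda_h\setminus\{0\}}\nabla g\big(X(a+y)-X(a)\big),\\
 E[\phi](a)&=\int_{\T^d}\nabla g\big(X(a+y)-X(a)\big)\dd y,
\end{align*}
and we define the lattice correction as $R_h[\phi]=h^{-2}(E_h[\phi]-E[\phi])$.
\end{definition}

Since $\nabla g$ is odd, every solution of
\begin{equation}\label{eq:embedded}
 \partial_t^2\phi=\varepsilon^{-2}E_h[\phi]
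 =\varepsilon^{-2}E[\phi]+\lambda_hR_h[\phi]
\end{equation}
yields an exact solution $x_a(t)=a+\phi(t,a)$, $a\in\Lambda_h$, of
\eqref{eq:newton}. For this, it is enough that \eqref{eq:embedded} holds on the
sites.

\begin{definition}[Stored energy]
For $F\in\R^{d\times d}$ with $\det F>0$, we set
\[
 W(F)=\frac12\int_0^\infty
 \Big(\SI_z\,p_\tau(Fz)-p_\tau(0)\mathbf 1_{\tau\le1}\Big)\dd\tau ,
\]
and we write $R_0[\phi]=\dv DW(I+\nabla\phi)$.
\end{definition}

The integrand is bounded for $\tau\le1$, and it decays exponentially by
\eqref{eq:poisson}.

\begin{remark}[Connection to the Epstein zeta function]
Let $Z_F(\nu)$ be the meromorphic continuation of
$\sum_{z\in\Lambda\setminus\{0\}}|Fz|^{-\nu}$ \cite{Epstein}. With
$\alpha=(d-\nu)/2$, the usual splitting of the Mellin integral reads
\begin{multline*}
 \frac{\Gamma(\nu/2)}{4^\alpha\pi^{d/2}}Z_F(\nu)
 =\int_0^1\tau^{\alpha-1}\sum_{z\ne0}p_\tau(Fz)\dd\tau
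 +\int_1^\infty\tau^{\alpha-1}\SI_z\,p_\tau(Fz)\dd\tau\\
 -\frac1{\alpha\det F}-\frac{2}{(4\pi)^{d/2}\nu}.
\end{multline*}
Letting $\alpha\to1$, we find, up to additive constants independent of $F$,
\[
 W(F)=\frac{\Gamma(d/2-1)}{8\pi^{d/2}}Z_F(d-2)\quad(d\ge3),\qquad
 W(F)=\frac1{4\pi}Z_F'(0)\quad(d=2).
\]
\end{remark}

The central result of this section states that $R_h$ behaves like a quasilinear
differential operator of second order. The bound is uniform in $h$ and includes
wavelengths below the lattice spacing.

\begin{theorem}[Expansion of the lattice correction]\label{thm:force}
There exist $A\ge16\pi e$ and $n$-linear maps
$m_h^{(n)}(k):(\mathbb C^d)^n\to\mathbb C^d$, for $n\ge1$ and $h\in[0,1]$, such
that, with $\kappa=|k_1|+\dots+|k_n|$,
\begin{align}
 \big|m_h^{(n)}(k)\big|&\le A^n\kappa\,|k_1|\cdots|k_n|,\label{eq:symbol1}\\
 \big|m_h^{(n)}(k)-m_0^{(n)}(k)\big|&\le A^nh^2\kappa^3|k_1|\cdots|k_n|.
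 \label{eq:symbol2}
\end{align}
If $h$ is admissible or zero and $\phi$ is a displacement with
$\sum_k|k||\hat\phi_k|\le1/(2A)$, then
\begin{equation}\label{eq:series}
 R_h[\phi]=\sum_{n=1}^\infty m_h^{(n)}(D)[\phi,\dots,\phi].
\end{equation}
Furthermore, $W$ is real analytic near $F=I$.
\end{theorem}

The proof needs two lemmas. Both are formulated in terms of the Schwartz norm
\[
 \mathcal N(\psi)=\sup_{z\in\R^d}(1+|z|)^{d+5}
 \Big(|\psi(z)|+\sum_{j=0}^3|\nabla^j\hat\psi(z)|\Big).
\]
The first one controls the kernels that arise from a Taylor expansion of the
heat kernel.

\begin{lemma}\label{lem:kernels}
Let $l\ge1$ and $0\le j\le l$. For unit vectors $v_i,w_i\in\mathbb C^d$, the
function
\[
 \psi(z)=\frac1{l!}\nabla^lp_1(z)[v_1,\dots,v_l]\,(w_1\cdot z)\cdots(w_j\cdot z)
\]
satisfies $\mathcal N(\psi)\le C^l$.
\end{lemma}

\begin{proof}
By the Leibniz rule, a derivative of $\psi$ of order $i$ is a sum of at most
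$(l+1)^i$ terms. By Lemma~\ref{lem:gauss}, each of them is bounded by
\[
 \frac{(l+i)!}{l!}(8e)^{l+i}e^{-|z|^2/8}.
\]
Thus every fixed Schwartz seminorm of $\psi$ grows at most exponentially in $l$,
and finitely many of these control $\mathcal N(\psi)$.
\end{proof}

The second lemma concerns the sum-integrals
\[
 S_\psi(r,\xi)=\SI_z\,r^{-d}\psi(z/r)e^{2\pi i\xi\cdot z},\qquad r>0,\ \xi\in\R^d .
\]
Its first part is a quantitative form of the observation in
\cite{BuchheitKessler} that subtracting the integral makes a singular lattice sum
regular at $\xi=0$. Its second part also covers wave vectors near the nonzero
points of $\Lambda^*$, where this regularity is lost.

\begin{lemma}\label{lem:sums}
Let $\psi$ be a Schwartz function.
\begin{enumerate}
\item[(i)] If $\psi(0)=0$, then for $|\xi|\le q_\Lambda/2$ and $0\le j\le3$,
\[
 |\nabla_\xi^jS_\psi(r,\xi)|\le C\mathcal N(\psi)(1+r)^{-d-2}.
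\]
\item[(ii)] If $\hat\psi(0)=0$, then for all $\xi,\eta\in\R^d$,
\[
 \int_0^\infty|S_\psi(r,\xi)-S_\psi(r,\eta)|\frac{\mathrm dr}r\le C\mathcal N(\psi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\mathcal N(\psi)=1$. By \eqref{eq:poisson},
\begin{equation}\label{eq:twoforms}
 S_\psi(r,\xi)=r^{-d}\sum_{z\in\Lambda}\psi(z/r)e^{2\pi i\xi\cdot z}-\hat\psi(-r\xi)
 =\sum_{q\in\Lambda^*\setminus\{0\}}\hat\psi\big(r(q-\xi)\big).
\end{equation}
We use the first form for $r\le1$ and the second form for $r\ge1$. For
$j\le3$, we have
\begin{equation}\label{eq:smallr}
 r^{-d}\sum_{z\ne0}|z|^j|\psi(z/r)|\le r^5\sum_{z\ne0}|z|^{j-d-5}\le Cr^5 .
\end{equation}

In case (i), the term $z=0$ vanishes. Hence \eqref{eq:smallr} and the
boundedness of $\nabla^j\hat\psi$ give the claim for $r\le1$. For $r\ge1$, we use
$|q-\xi|\ge|q|/2$ and obtain the bound
$r^j\sum_{q\ne0}(r|q|/2)^{-d-5}\le Cr^{-d-2}$.

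In case (ii), we have $|\hat\psi(\zeta)|\le\min\{|\zeta|,|\zeta|^{-d-5}\}$.
Therefore, for every $\zeta\in\R^d$,
\begin{equation}\label{eq:dilation}
 \int_0^\infty|\hat\psi(r\zeta)|\frac{\mathrm dr}r\le2,\qquad
 \int_1^\infty|\hat\psi(r\zeta)|\frac{\mathrm dr}r\le C(1+|\zeta|)^{-d-5}.
\end{equation}
For $r\le1$, the term $z=0$ cancels in the difference. The other terms are
controlled by \eqref{eq:smallr} and the first bound in \eqref{eq:dilation}. For
$r\ge1$, we use the second bound and the fact that
$\sum_{q\in\Lambda^*}(1+|q-\xi|)^{-d-5}$ is bounded uniformly in $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:force}]
For $h>0$ and unit vectors $v_0,\dots,v_n\in\mathbb C^d$, we define
$m_h=v_0\cdot m_h^{(n)}(k)[v_1,\dots,v_n]$ by
\begin{equation}\label{eq:defm}
 m_h=\frac1{h\,n!}\int_0^\infty\SI_z\bigg(\nabla^{n+1}p_\tau(z)[v_0,\dots,v_n]
 \prod_{j=1}^n\frac{e^{2\pi ihk_j\cdot z}-1}h\bigg)\dd\tau .
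\end{equation}
We will substitute $\tau=r^2$ and use
\begin{equation}\label{eq:quotient}
 \frac{e^{2\pi ihk_j\cdot z}-1}h
 =2\pi i\,k_j\cdot z\int_0^1e^{2\pi iht_jk_j\cdot z}\dd t_j .
\end{equation}

We begin with long waves, $h\kappa\le q_\Lambda/2$. Let
\[
 \psi(z)=\frac1{n!}\nabla^{n+1}p_1(z)[v_0,\dots,v_n]\prod_{j=1}^n(2\pi i\,k_j\cdot z).
\]
By Lemma~\ref{lem:kernels}, $\mathcal N(\psi)\le C^n|k_1|\cdots|k_n|$. Applying
\eqref{eq:quotient} to all factors gives
\[
 m_h=\frac2h\int_0^\infty\int_{[0,1]^n}
 S_\psi\big(r,h(t_1k_1+\dots+t_nk_n)\big)\dd t\dd r .
\]
For all $k$, we define the limiting symbol by
\begin{equation}\label{eq:defm0}
 m_0=\int_0^\infty(k_1+\dots+k_n)\cdot\nabla_\xi S_\psi(r,0)\dd r .
\end{equation}
It satisfies \eqref{eq:symbol1} by Lemma~\ref{lem:sums}(i). The function $\psi$
is odd, and so is $S_\psi(r,\cdot)$. Its Taylor expansion at $\xi=0$ thus has no
terms of order zero and two, and the linear term produces $m_0$. Now
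Lemma~\ref{lem:sums}(i) with $j=1$ and $j=3$ yields \eqref{eq:symbol1} and
\eqref{eq:symbol2}.

We move on to short waves, $h\kappa>q_\Lambda/2$. By symmetry, we may assume that
$k_1$ is the longest of the $k_j$, so that $\kappa\le n|k_1|$. Let $\tilde\psi$
be defined as $\psi$, but without the factor $2\pi i\,k_1\cdot z$. It is the
product of a derivative of $p_1$ of order $n+1$ and a polynomial of degree $n-1$.
Its integral therefore vanishes by integration by parts. We apply
\eqref{eq:quotient} for $j\ge2$ only. With $\xi_t=h(t_2k_2+\dots+t_nk_n)$, this
gives
\[
 m_h=\frac2{h^2}\int_0^\infty\int_{[0,1]^{n-1}}
 \Big(S_{\tilde\psi}(r,\xi_t+hk_1)-S_{\tilde\psi}(r,\xi_t)\Big)\dd t\,
 \frac{\mathrm dr}r .
\]
Lemma~\ref{lem:kernels} and Lemma~\ref{lem:sums}(ii) show that
$|m_h|\le C^nh^{-2}|k_2|\cdots|k_n|$. As
$h^{-2}\le4q_\Lambda^{-2}n\kappa|k_1|$, we obtain \eqref{eq:symbol1}. The bound
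\eqref{eq:symbol2} then follows from $|m_h-m_0|\le|m_h|+|m_0|$ and
$1\le(2h\kappa/q_\Lambda)^2$. In both regimes, we have proved
\eqref{eq:symbol1} with the absolute value inside the $\tau$-integral of
\eqref{eq:defm}.

Next, we prove \eqref{eq:series} for admissible $h$. We insert \eqref{eq:heat}
into Definition~\ref{def:fields} and use $X(a+j)=X(a)+j$ for $j\in\Z^d$. This
unfolds the sum to $h\Lambda\setminus\Z^d$ and the integral to $\R^d$. The missing
terms $y\in\Z^d$ can be added, as $\sum_{j\in\Z^d}\nabla p_\tau(j)=0$. After
rescaling $y$ by $h$ and $\tau$ by $h^2$, we arrive at
\[
 R_h[\phi](a)=\frac1h\int_0^\infty
 \SI_z\,\nabla p_\tau\Big(z+\frac{\phi(a+hz)-\phi(a)}h\Big)\dd\tau .
\]
We expand $\nabla p_\tau$ in a Taylor series around $z$ and $\phi$ in a Fourier
series. The term of order zero is odd in $z$ and drops out. By
Lemma~\ref{lem:gauss}, the absolute values of the terms of order $n$ add up to at
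most
\[
 8e(n+1)\tau^{-(d+1)/2}\Big(16\pi e\sum_k|k||\hat\phi_k|\Big)^ne^{-|z|^2/(8\tau)}.
\]
For fixed $\tau$, the series can thus be exchanged with the sum-integral. By the
absolute version of \eqref{eq:symbol1}, it can then be exchanged with the
$\tau$-integral. This proves \eqref{eq:series}.

Finally, we consider $h=0$. The same expansion gives, for small
$B\in\R^{d\times d}$,
\[
 W(I+B)-W(I)=\sum_{l=1}^\infty\frac1{2\,l!}\int_0^\infty
 \SI_z\,\nabla^lp_\tau(z)[Bz,\dots,Bz]\dd\tau .
\]
Indeed, the $l$th term equals $\int_0^\infty S_\chi(r,0)\,r\dd r$ with
$\chi(z)=\nabla^lp_1(z)[Bz,\dots,Bz]/l!$. After expanding $B$ in its entries,
Lemma~\ref{lem:kernels} and Lemma~\ref{lem:sums}(i) bound this term by
$(C|B|)^l$. Hence $W$ is analytic near $I$, and we may differentiate term by
term. After enlarging $A$, we obtain that $v_0\cdot R_0[\phi]$ equals
\[
 \sum_{n=1}^\infty\frac1{2\,n!}\int_0^\infty\SI_z\,(z\cdot\nabla_a)
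 \nabla^{n+1}p_\tau(z)\big[v_0,\nabla\phi(a)z,\dots,\nabla\phi(a)z\big]\dd\tau .
\]
The symbol of the $n$th term is \eqref{eq:defm0}.
\end{proof}

We denote by $R_h^{\mathrm{nl}}$ the part of the series \eqref{eq:series} with
$n\ge2$.

\begin{corollary}\label{cor:force}
Let $h$ be admissible or zero, and let $\phi,\tilde\phi$ be real with
$\|\jD\phi\|_\rho\le\beta$ and $\|\jD\tilde\phi\|_\rho\le\beta$, where
$\beta\le1/(2A)$. Then
\begin{align}
 \big[R_h[\phi]-R_h[\tilde\phi]\big]_\rho
 &\le C\gamma^{-1}\|\jD(\phi-\tilde\phi)\|_\rho,\label{eq:Rlip}\\
 \big[R_h^{\mathrm{nl}}[\phi]-R_h^{\mathrm{nl}}[\tilde\phi]\big]_\rho
 &\le C\beta\gamma^{-1}\|\jD(\phi-\tilde\phi)\|_\rho .\label{eq:Rnl}
\end{align}
If the assumption holds with $\rho=2\sigma$, then also
\begin{equation}\label{eq:Rcons}
 \big[R_h[\phi]-R_0[\phi]\big]_\sigma
 \le Ch^2\sigma^{-2}\gamma^{-1}\|\jD\phi\|_{2\sigma}.
\end{equation}
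\end{corollary}

\begin{proof}
We write the difference of the $n$th terms as a telescoping sum. By
\eqref{eq:symbol1} and Lemma~\ref{lem:norms}(ii), it is bounded by
$nA^n\beta^{n-1}\gamma^{-1}\|\jD(\phi-\tilde\phi)\|_\rho$. Summation over $n\ge1$
or $n\ge2$ gives the first two estimates. The third follows from
\eqref{eq:symbol2} and Lemma~\ref{lem:norms}(ii), since
$\kappa^2\le2\sigma^{-2}\prod_je^{\sigma\langle k_j\rangle}$.
\end{proof}

\section{Elastic limit at the critical scaling}\label{sec:elastic}

From now on, the particles are labelled by the sites $a\in\Lambda_h$, and $x_a$
denotes the solution of \eqref{eq:newton}, lifted to $\R^d$, with
\begin{equation}\label{eq:data}
 x_a(0)=a,\qquad \dot x_a(0)=u_0(a).
\end{equation}

\begin{theorem}[Elastic limit]\label{thm:elastic}
Let $\Lambda$ be any lattice of covolume one and let $\sigma,M,\bar\lambda>0$.
There exist $T,C>0$, depending only on these data, with the following property.
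Let $u_0:\T^d\to\R^d$ be divergence-free with $|u_0|_{2\sigma}\le M$, and let
$\lambda\in[0,\bar\lambda]$. Then \eqref{eq:elastic} has a solution $X$ on
$[0,T]$, analytic in space, with $X(0,a)=a$ and $\partial_tX(0,a)=u_0(a)$.
For all admissible $h$ and all $\varepsilon>0$ with $\lambda_h\le\bar\lambda$,
\[
 |x_a(t)-X(t,a)|+|\dot x_a(t)-\partial_tX(t,a)|
 \le C\big(\varepsilon+|\lambda_h-\lambda|\big)|u_0|_{2\sigma}
\]
holds for all $a\in\Lambda_h$ and $t\in[0,T]$.
\end{theorem}

In view of Corollary~\ref{cor:force}, the remaining obstacle in
\eqref{eq:embedded} is the large nonlinear term $\varepsilon^{-2}E[\phi]$. In
Section~\ref{sub:variables}, we introduce variables in which it becomes linear
with constant coefficients. In Section~\ref{sub:existence}, we solve the particle
system and the elastic equation on a common time interval, and we then compare
the two solutions.

\subsection{Plasma oscillations in Lagrangian variables}\label{sub:variables}

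Let $\QQ=\nabla\Delta^{-1}\dv$ be the projection onto gradients and let
$\PP=I-\QQ$. Their symbols are orthogonal projections, with $\QQ=0$ at $k=0$. For
a displacement $\phi$, we write $F=I+\nabla\phi$, $J=\det F$, and
$\adj F=JF^{-1}$, and we define
\[
 L_FV=\PP(F^\top V)+\QQ\big((\adj F)V\big).
\]
The first term is the classical Weber variable of Lagrangian fluid mechanics. We
will use the Piola identity
\begin{equation}\label{eq:piola}
 \dv\big((\adj F)\,v\circ X\big)=J\,(\dv v)\circ X .
\end{equation}

\begin{lemma}[Gauss's law]\label{lem:gausslaw}
For every displacement $\phi$,
\[
 L_FE[\phi]=-\nabla\Delta^{-1}(J-1).
\]
If $\phi$ is twice continuously differentiable in time and $V=\partial_t\phi$,
then
\begin{align}
 \QQ L_FV&=\nabla\Delta^{-1}\partial_tJ,\label{eq:dtJ}\\
 \partial_t(L_FV)&=L_F\partial_tV+\QQ\big(\adj'(F)[\nabla V]\,V\big),\label{eq:dtL}
\end{align}
where $\adj'$ is the derivative of the polynomial map $\adj$.
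\end{lemma}

\begin{proof}
The image of the Lebesgue measure under $X$ has the density
$\varrho=1/(J\circ X^{-1})$. With $\Phi=g*\varrho$, we have
$E[\phi]=-(\nabla\Phi)\circ X$. Hence $F^\top E[\phi]=-\nabla(\Phi\circ X)$ is
annihilated by $\PP$. As $-\Delta\Phi=\varrho-1$, the identity \eqref{eq:piola}
gives $\dv((\adj F)E[\phi])=1-J$, which proves the first claim. It also gives
$\dv((\adj F)V)=\partial_tJ$ and thus \eqref{eq:dtJ}. Finally, \eqref{eq:dtL}
follows from the product rule, because $(\nabla V)^\top V=\nabla|V|^2/2$ is a
gradient.
\end{proof}

We are led to the unknowns $U=(\phi,w,b)$, where $w$ stands for $L_FV$ and $b$
for $\varepsilon^{-1}\nabla\Delta^{-1}(J-1)$. We regard $V=L_F^{-1}w$ and
\[
 G_{h,\lambda}=\QQ\big(\adj'(F)[\nabla V]\,V\big)+\lambda L_FR_h[\phi]
\]
as functions of $(\phi,w)$, and we consider the system
\begin{equation}\label{eq:system}
 \partial_tU=\varepsilon^{-1}\mathcal JU+(V,G_{h,\lambda_h},0),\qquad
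 \mathcal J(\phi,w,b)=(0,-\QQ b,\QQ w),
\end{equation}
with initial value $U_0=(0,u_0,0)$. We measure $U$ by
\[
 \|U\|_\rho=\|\jD\phi\|_\rho+\|(w,b)\|_\rho .
\]
The symbol of $\mathcal J$ is skew-symmetric and does not act on $\phi$. Thus
$e^{t\mathcal J/\varepsilon}$ leaves $\phi$ unchanged and preserves the Euclidean
norm of each $(\hat w_k,\hat b_k)$. Moreover, $\mathcal JU_0=0$, since $u_0$ is
divergence-free.

\subsection{Uniform existence and convergence}\label{sub:existence}

In this subsection, constants depend only on $\Lambda$, $\sigma$, $M$, and
$\bar\lambda$. For $\delta>0$, let $\mathcal K_\rho$ be the set of real $U$ with
\[
 \|U\|_\rho<\infty,\qquad \|\jD\phi\|_\rho\le\delta,\qquad \|w\|_\rho\le2M .
\]

\begin{lemma}\label{lem:lipschitz}
There exist $\delta,C_0>0$, independent of $\gamma$, such that for
$\rho\in[\sigma,2\sigma]$, $\lambda\in[0,\bar\lambda]$, $h$ admissible or zero,
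and $U,\tilde U\in\mathcal K_\rho$,
\begin{multline*}
 \|V-\tilde V\|_\rho+\gamma[\jD(V-\tilde V)]_\rho
 +\gamma[G_{h,\lambda}-\tilde G_{h,\lambda}]_\rho\\
 \le C_0\big(\|\jD(\phi-\tilde\phi)\|_\rho+\|w-\tilde w\|_\rho\big).
\end{multline*}
\end{lemma}

\begin{proof}
We have $L_I=I$, and the entries of $F^\top$ and $\adj F$ are polynomials in
$\nabla\phi$. By Lemma~\ref{lem:norms}(i), the operator $L_F-L_{\tilde F}$ has
norm at most $C\|\jD(\phi-\tilde\phi)\|_\rho$ with respect to both
$\|\cdot\|_\rho$ and $[\,\cdot\,]_\rho$. We choose $\delta\le1/(2A)$ so small that
$L_F-I$ has norm at most $1/2$, and that the power series of $DW(F)$ and
$D^2W(F)$ converge absolutely in $\|\cdot\|_\rho$. The Neumann series then defines
$L_F^{-1}$ with norm at most $2$. Hence $\|V\|_\rho\le4M$, and the bound for
$V-\tilde V$ follows from
\[
 V-\tilde V=L_F^{-1}\big(w-\tilde w-(L_F-L_{\tilde F})\tilde V\big).
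\]
Lemma~\ref{lem:norms}(ii) gives the bound for $\jD(V-\tilde V)$.

Apart from the projections, $G_{h,\lambda}$ is a sum of products, each of which
contains exactly one factor $\nabla V$ or $R_h[\phi]$. By the above and by
\eqref{eq:Rlip}, this factor is bounded and Lipschitz continuous in
$[\,\cdot\,]_\rho$ with constants $C/\gamma$. The remaining factors are bounded
and Lipschitz continuous in $\|\cdot\|_\rho$. We conclude with
Lemma~\ref{lem:norms}(i).
\end{proof}

We now fix $\gamma$, and with it $T=\sigma/(2\gamma)$, such that
\begin{equation}\label{eq:gamma}
 C_0\gamma^{-1}(\delta+2M)\le\min\{\delta,M\}.
\end{equation}
In particular, $C_0/\gamma\le1/2$.

\begin{proposition}[Particle system]\label{prop:particles}
Under the assumptions of Theorem~\ref{thm:elastic}, the system \eqref{eq:system}
has a solution $U\in\mathcal K_\sigma$. It satisfies $x_a(t)=a+\phi(t,a)$ and
$\dot x_a(t)=V(t,a)$ for $a\in\Lambda_h$ and $t\le T$.
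\end{proposition}

\begin{proof}
Both $V$ and $G_{h,\lambda_h}$ vanish at $U=0$. By Lemma~\ref{lem:lipschitz},
Lemma~\ref{lem:norms}(iii), and \eqref{eq:gamma}, the map
\begin{equation}\label{eq:duhamel}
 U\mapsto U_0+\int_0^te^{(t-s)\mathcal J/\varepsilon}(V,G_{h,\lambda_h},0)(s)\dd s
\end{equation}
sends $\mathcal K_\sigma$ to itself and contracts distances by the factor $1/2$.
Let $U$ be its fixed point. As the radius of analyticity stays above $\sigma/2$,
the right hand side of \eqref{eq:system} is continuous in time together with all
spatial derivatives. Hence $U$, and then also $V=L_F^{-1}w$, is continuously
differentiable in time.

The equation for $b$ and \eqref{eq:dtJ} give
$\varepsilon\partial_tb=\nabla\Delta^{-1}\partial_tJ$. Since $b=0$ and $J=1$
initially, Lemma~\ref{lem:gausslaw} shows that
$\varepsilon b=\varepsilon\QQ b=-L_FE[\phi]$. By \eqref{eq:dtL}, the equation for
$w$ becomes
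\[
 L_F\big(\partial_tV-\varepsilon^{-2}E[\phi]-\lambda_hR_h[\phi]\big)=0 .
\]
At each fixed time, $L_F-I$ has norm at most $1/2$ with respect to $|\cdot|_0$,
by the same estimate as in Lemma~\ref{lem:lipschitz}. Thus $L_F$ is injective on
smooth functions, and $\phi$ solves \eqref{eq:embedded}. Its restriction to the
sites is a collision-free solution of \eqref{eq:newton} with the data
\eqref{eq:data}, and such a solution is unique.
\end{proof}

\begin{proposition}[Elastic equation]\label{prop:limit}
Under the assumptions of Theorem~\ref{thm:elastic}, the system
\begin{equation}\label{eq:limitsystem}
 \partial_t\phi=V,\qquad \partial_tw=\PP G_{0,\lambda}=\lambda\PP(F^\top R_0[\phi])
\end{equation}
has a solution $(\phi^0,w^0,0)\in\mathcal K_{2\sigma}$ with initial value $U_0$.
The map $X(t,a)=a+\phi^0(t,a)$ solves \eqref{eq:elastic}, and
$H=\QQ G_{0,\lambda}(\phi^0,w^0)$ satisfies
\begin{equation}\label{eq:H}
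 \|\jD\phi^0\|_{2\sigma}+\|H\|_\sigma+\|\partial_tH\|_\sigma\le C|u_0|_{2\sigma}.
\end{equation}
\end{proposition}

\begin{proof}
The contraction argument above applies in $\mathcal K_{2\sigma}$, with
$\mathcal J$ replaced by zero and $G_{h,\lambda_h}$ by $\PP G_{0,\lambda}$. It
yields a solution of norm at most $2|u_0|_{2\sigma}$. We have $\QQ w^0=0$ for all
times, so $J=1$ by \eqref{eq:dtJ}. Applying $\PP$ to \eqref{eq:dtL} gives
\begin{equation}\label{eq:projected}
 \PP(F^\top\partial_t^2X)=\lambda\PP(F^\top R_0[\phi^0]).
\end{equation}
Hence $F^\top(\lambda R_0[\phi^0]-\partial_t^2X)$ is a gradient $\nabla P$, which
is \eqref{eq:elastic}.

For \eqref{eq:H}, we use $\|\nabla f\|_{\rho-\sigma/2}\le C\|f\|_\rho$ twice. The
functions $\nabla\phi^0$, $V$, and $DW(F)-DW(I)$ are $O(|u_0|_{2\sigma})$ in
$\|\cdot\|_{2\sigma}$. Thus $R_0[\phi^0]$, $\partial_tF=\nabla V$,
$\partial_tw^0$, and $H$ are $O(|u_0|_{2\sigma})$ in $\|\cdot\|_{3\sigma/2}$. The
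same then holds for
\[
 \partial_tV=L_F^{-1}\big(\partial_tw^0-(\partial_tL_F)V\big)
 \quad\text{and}\quad \partial_tDW(F)=D^2W(F)[\nabla V].
\]
By the product rule, $\partial_tH$ is a sum of projected products of these
functions and their first spatial derivatives, which gives the bound in
$\|\cdot\|_\sigma$.
\end{proof}

With both solutions at hand, we prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm:elastic}]
We set $U^*=(\phi^0,w^0,\varepsilon H)\in\mathcal K_\sigma$. As $\QQ w^0=0$, we
have $\varepsilon^{-1}\mathcal JU^*=(0,-H,0)$. By \eqref{eq:limitsystem}, $U^*$
therefore solves \eqref{eq:system} with the additional source term
$(0,e,\varepsilon\partial_tH)$, where
\[
 e=L_F\Big((\lambda-\lambda_h)R_0[\phi^0]
 +\lambda_h\big(R_0[\phi^0]-R_h[\phi^0]\big)\Big),\qquad F=I+\nabla\phi^0 .
\]
Its initial value differs from $U_0$ by $(0,0,\varepsilon H(0))$. We use
\eqref{eq:Rlip}, \eqref{eq:Rcons}, \eqref{eq:H}, and
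$h^2\le h\le\bar\lambda^{1/2}\varepsilon$, and we find
\[
 [e]_\sigma+\varepsilon[\partial_tH]_\sigma+\varepsilon|H(0)|_\sigma
 \le C\big(\varepsilon+|\lambda_h-\lambda|\big)|u_0|_{2\sigma}.
\]
Let $U$ be the solution from Proposition~\ref{prop:particles}. Duhamel's formula
and the contraction property of \eqref{eq:duhamel} give
\[
 \|U-U^*\|_\sigma\le\tfrac12\|U-U^*\|_\sigma
 +C\big(\varepsilon+|\lambda_h-\lambda|\big)|u_0|_{2\sigma}.
\]
The norm $\|\cdot\|_\sigma$ dominates the maximum norm, so the estimate for the
positions follows. The estimate for the velocities follows from
Lemma~\ref{lem:lipschitz}.
\end{proof}

The elastic equation remains valid for arbitrarily large $\lambda_h$ on the time
scale of its shear waves.

\begin{corollary}[Elastic limit beyond the critical scaling]\label{cor:fast}
Let $u_0$, $T$, and $C$ be as in Theorem~\ref{thm:elastic} with $\bar\lambda=1$,
and let $\lambda_h\ge1$. Then \eqref{eq:elastic} with $\lambda=\lambda_h$ has a
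solution $X$ with the same initial data on $[0,T\lambda_h^{-1/2}]$, and on this
interval
\[
 \lambda_h^{1/2}|x_a(t)-X(t,a)|+|\dot x_a(t)-\partial_tX(t,a)|\le Ch|u_0|_{2\sigma}.
\]
\end{corollary}

\begin{proof}
In the time variable $\lambda_h^{1/2}t$, the parameters
$(\varepsilon,\lambda_h,u_0)$ become $(h,1,\lambda_h^{-1/2}u_0)$. We apply
Theorem~\ref{thm:elastic} and scale back.
\end{proof}

\section{Shear flows and optimality of the Euler threshold}\label{sec:shear}

\subsection{Model description}

We now let the layers of a crystal slide over one another. In order that they
resist this motion, we place the particles of each layer above the holes of the
previous one.

\begin{definition}[Staggered lattices]
For $\ell\in\{\frac12,1,\frac32,\dots\}$ and $\mathbf 1=(1,\dots,1)\in\Z^{d-1}$, we
set
\[
 \Lambda^{(\ell)}=\ell^{-1/d}
 \Big\{\big(y+\tfrac j2\mathbf 1,\,j\ell\big):y\in\Z^{d-1},\ j\in\Z\Big\}.
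\]
\end{definition}

This lattice has covolume one. For $d=3$ and $\ell=1/2$, it is the body-centred
cubic lattice, which minimises the Coulomb energy among three-dimensional
lattices \cite{MuratovNovaga}. In this section, we only use the spacings
\[
 h=\ell^{1/d-1}/K,\qquad K\in\{2,4,6,\dots\}.
\]
They are admissible, and the sites form $K$ equally populated layers at the
heights $a_d\in\Z/K$.

\begin{definition}[Dynamical matrix]
For $\xi\in\R^d\setminus\Lambda^*$, we set
\[
 \mathcal D(\xi)=\int_0^\infty\sum_{z\in\Lambda}\nabla^2p_\tau(z)
 \big(1-\cos(2\pi\xi\cdot z)\big)\dd\tau .
\]
\end{definition}

If the sum is replaced by an integral, then the integrand becomes
$4\pi^2\xi\xi^\top e^{-4\pi^2\tau|\xi|^2}$, which integrates to
$\xi\xi^\top/|\xi|^2$. Together with Lemma~\ref{lem:sums}(ii), this shows that
$\mathcal D$ is well-defined. By \eqref{eq:defm}, it also shows that
\begin{equation}\label{eq:Dm}
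 \mathcal D(hk)=\frac{kk^\top}{|k|^2}-h^2m_h^{(1)}(k).
\end{equation}

\begin{proposition}[Stability of the layers]\label{prop:stable}
Let $\Lambda=\Lambda^{(\ell)}$, where either $d\ge2$ and $\ell$ is sufficiently
large, or $d=3$ and $\ell=1/2$. Then there exists $c>0$ such that
\[
 \mathcal D(\xi e_d)\ge c\,\xi^2I,\qquad 0<|\xi|\le\ell^{1/d-1}/2 .
\]
The shear modulus
$\mu_\ell=\lim_{\xi\to0}\mathcal D_{11}(\xi e_d)/(2\pi\xi)^2$ is positive, and
$\mu_\ell\to0$ as $\ell\to\infty$.
\end{proposition}

The proof is an explicit computation and is given in Appendix~\ref{app:sums}.

\subsection{Rigidity beyond the critical scaling}

The time interval in Corollary~\ref{cor:fast} shrinks as $\lambda_h\to\infty$.
For shear flows, stability allows us to reach times of order one.

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $\Lambda$ be as in Proposition~\ref{prop:stable} and let $\sigma,M>0$. There
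exist $\lambda_0,T,C>0$, depending only on these data, with the following
property. If $\lambda_h\ge\lambda_0$, and if $u_0$ depends only on $a_d$ and
satisfies $|u_0|_\sigma\le M$ and $\sum_{a\in\Lambda_h}u_0(a)=0$, then
\[
 |x_a(t)-a|\le C\lambda_h^{-1/2},\qquad |\dot x_a(t)|\le2M,
 \qquad a\in\Lambda_h,\ t\in[0,T].
\]
\end{theorem}

We first observe that the continuous field is linear on layered displacements.

\begin{lemma}\label{lem:layered}
If a displacement $\phi$ depends only on $a_d$ and has mean zero, then
$E[\phi]=-\phi_de_d$.
\end{lemma}

\begin{proof}
In the notation of the proof of Lemma~\ref{lem:gausslaw}, $\varrho$ and $\Phi$
depend only on the last coordinate, and $J=1+\partial_d\phi_d$. Hence $E[\phi]$
depends only on $a_d$, is parallel to $e_d$, and satisfies
$\partial_d(e_d\cdot E[\phi])=1-J=-\partial_d\phi_d$. Its mean vanishes because
$\nabla g$ is odd.
\end{proof}

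\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We look for $\phi$ among the real trigonometric polynomials in $a_d$ with
frequencies $0<|k|\le K/2$. For such $\phi$, if small enough,
Lemma~\ref{lem:layered}, Theorem~\ref{thm:force}, and \eqref{eq:Dm} give
\begin{equation}\label{eq:layeredforce}
 \varepsilon^{-2}E_h[\phi]=-\Omega^2\phi+\lambda_hR_h^{\mathrm{nl}}[\phi],
\end{equation}
where $\Omega$ has the symbol $\Omega_k=\varepsilon^{-1}\mathcal D(hke_d)^{1/2}$.
By Proposition~\ref{prop:stable},
\begin{equation}\label{eq:Omega}
 \langle k\rangle|\Omega_k^{-1}|\le C_1\lambda_h^{-1/2},\qquad 0<|k|\le K/2 .
\end{equation}

Let $\Pi$ be the linear map that sends $e^{2\pi ika_d}$ to $e^{2\pi ik'a_d}$,
where $k'\equiv k$ modulo $K$ and $|k'|\le K/2$. If $|k'|=K/2$, we take the
average of both choices, and if $k'=0$, we delete the mode. Then $\Pi$ preserves
real functions and increases neither $|\cdot|_\sigma$ nor $[\,\cdot\,]_\sigma$.
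Furthermore, $\Pi f=f$ on the sites whenever the sum of $f$ over the sites
vanishes. This is the case for $u_0$. It is also the case for
$R_h^{\mathrm{nl}}[\phi]$ by \eqref{eq:layeredforce}, since $E_h[\phi]$ sums to
zero by the oddness of $\nabla g$, and $\Omega^2\phi$ contains no frequency
divisible by $K$. Therefore, a fixed point of
\[
 \phi\mapsto\frac{\sin(t\Omega)}\Omega\Pi u_0
 +\lambda_h\int_0^t\frac{\sin((t-s)\Omega)}\Omega\,\Pi R_h^{\mathrm{nl}}[\phi(s)]\dd s
\]
solves \eqref{eq:embedded} on the sites with the data \eqref{eq:data}.

We consider this map on the ball $\|\jD\phi\|_\sigma\le\beta$ with
$\beta=2C_1M\lambda_h^{-1/2}$, and we choose $\lambda_0$ such that
$\beta\le1/(2A)$. By \eqref{eq:Omega}, the first term has norm at most $\beta/2$.
Let $C_2$ be the constant in \eqref{eq:Rnl}. By Lemma~\ref{lem:norms}(iii), the
Lipschitz constant of the second term is at most
\[
 C_1\lambda_h^{1/2}\cdot C_2\beta\gamma^{-1}=2C_1^2C_2M\gamma^{-1}.
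\]
This equals $1/2$ for $\gamma=4C_1^2C_2M$, which is independent of $h$ and
$\varepsilon$. The map thus has a fixed point in the ball, on the time interval
with $T=\sigma/(2\gamma)$. This proves the bound for the positions.
Differentiating the fixed point equation gives
$\|\partial_t\phi\|_\sigma\le M+\lambda_hC_2\beta^2\gamma^{-1}=2M$.
\end{proof}

\subsection{Results and discussion}

We now take
\[
 u_0(x)=\sin(2\pi x_d)\,e_1,
\]
which is a stationary solution of the incompressible Euler equation. Let
\[
 f_N(t)=\frac1N\sum_{a\in\Lambda_h}\delta_{(x_a(t),\dot x_a(t))}
\]
be the empirical measure on $\T^d\times\R^d$. We say that the Euler limit holds
if, for some $t_0>0$,
\[
 \int_0^{t_0}\!\!\int\chi(t,x,v)\dd f_N(t)\dd t\;\to\;
 \int_0^{t_0}\!\!\int_{\T^d}\chi\big(t,x,u_0(x)\big)\dd x\dd t
\]
for all continuous $\chi$ of compact support. This requirement is weaker than
convergence at each time, so that its failure is the stronger statement.

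\begin{theorem}[Optimality of the Euler threshold]\label{thm:optimal}
Let $\Lambda=\Lambda^{(\ell)}$ be as in Proposition~\ref{prop:stable}, and
consider any sequence with $K\to\infty$ and $\varepsilon\to0$.
\begin{enumerate}
\item[(i)] If $\lambda_h\to\lambda\in[0,\infty)$, then, on an interval $[0,T]$,
$f_N(t)$ converges weakly to a monokinetic measure of uniform density. The
restriction of this limit to any interval $[0,t_0]$ determines the number
$\lambda\mu_\ell$.
\item[(ii)] If $\lambda_h\to\infty$, then the current
$N^{-1}\sum_a\dot x_a\delta_{x_a}$ converges to zero as a distribution on
$(0,T)\times\T^d$ for some $T>0$.
\item[(iii)] The Euler limit holds if and only if $\varepsilon N^{1/d}\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By Theorem~\ref{thm:elastic}, $f_N(t)$ converges to the image of the Lebesgue
measure under $(X,\partial_tX)(t,\cdot)$. As $X(t,\cdot)$ is a volume-preserving
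diffeomorphism, this measure has uniform density and the velocity field
$u=\partial_tX\circ X^{-1}$. The limit determines $u$, and hence its flow $X$.
Now $\phi^0=tu_0+O(t^2)$ in all spatial derivatives, so that
\eqref{eq:projected} gives
\[
 \PP(F^\top\partial_t^2X)=\lambda t\,\PP\,m_0^{(1)}(D)u_0+O(t^2).
\]
The projection $\PP$ does not change the first component of a field that depends
only on $a_d$. Letting $h\to0$ in \eqref{eq:Dm} and using \eqref{eq:symbol2}, we
find $e_1\cdot m_0^{(1)}(\pm e_d)e_1=-4\pi^2\mu_\ell$. Thus
\begin{equation}\label{eq:onset}
 e_1\cdot\PP(F^\top\partial_t^2X)=-4\pi^2\lambda\mu_\ell\,t\sin(2\pi a_d)+O(t^2),
\end{equation}
and $X$ determines $\lambda\mu_\ell$.

(ii) Let $\chi$ be a smooth vector field with compact support in
$(0,T)\times\T^d$. By Theorem~\ref{thm:rigid} and an integration by parts,
\begin{align*}
 \int_0^T\dot x_a\cdot\chi(t,x_a)\dd t
 &=\int_0^T\dot x_a\cdot\chi(t,a)\dd t+O(\lambda_h^{-1/2})\\
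 &=-\int_0^T(x_a-a)\cdot\partial_t\chi(t,a)\dd t+O(\lambda_h^{-1/2}).
\end{align*}
The right hand side is $O(\lambda_h^{-1/2})$, uniformly in $a$.

(iii) The condition means $\lambda_h\to0$. In this case, the map $X$ from (i)
solves the Euler equation, and $u=u_0$ by the uniqueness of smooth solutions.
Conversely, suppose that the Euler limit holds and that
$\lambda_h\to\lambda\in(0,\infty]$ along a subsequence. If $\lambda<\infty$, then
$u=u_0$ for small times. Hence $X(t,a)=a+tu_0(a)$ and $\partial_t^2X=0$, which
contradicts \eqref{eq:onset}. If $\lambda=\infty$, then the velocities are bounded
by Theorem~\ref{thm:rigid}. The Euler limit thus implies that the current
converges to $u_0$ for small times, which contradicts (ii).
\end{proof}

Part (iii) is Rosenzweig's conjecture. The failure is not caused by heating, as
the limit at the critical scaling is still monokinetic. Part (i) has a further
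consequence. The modulus $\mu_\ell$ takes infinitely many values, so the same
macroscopic initial datum and the same $\lambda>0$ lead to infinitely many
different limits. Hence no uniquely solvable evolution equation for the limit of
the empirical measure alone can describe the critical regime. Some information on
the microscopic arrangement has to be retained, and in \eqref{eq:elastic} it is
carried by the deformed lattice $F\Lambda$.

\section{Conclusions and outlook}\label{sec:conclusions}

We have derived incompressible nonlinear elastodynamics from Newton's equations
for point charges with the exact Coulomb interaction. The integral part of the
force enforces incompressibility, and the difference between sum and integral
supplies the elastic stress. This establishes the dynamical Cauchy--Born rule for
Coulomb crystals with analytic data, with the Epstein zeta function in place of
the divergent lattice energy. We have then shown that the known condition for the
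Euler limit is necessary in every dimension $d\ge2$.

Our results concern exact lattices on the torus, analytic velocities, and a time
interval that is independent of $N$ but may be short. Analyticity takes the place
of a stability assumption. For lattices that are stable at all wave vectors, we
expect the elastic limit to hold for smooth data as long as the deformation
remains smooth and stable. We have not treated nonuniform backgrounds or other
Riesz interactions, where the fast oscillations no longer have constant
coefficients in our variables. The critical regime for disordered initial
positions also remains open.

\appendix

\section{Lattice sums for staggered lattices}\label{app:sums}

Here we prove Proposition~\ref{prop:stable}.

\subsection{Evaluation of the dynamical matrix}

We write $\mathcal D=\mathcal D(\xi e_d)$ and $\vartheta=2\pi\ell^{1-1/d}\xi$, so
that $0<|\vartheta|\le\pi$. After rescaling $\tau$,
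\[
 \mathcal D=\ell\int_0^\infty\sum_{j\in\Z}\sum_{y\in\Z^{d-1}}
 \nabla^2p_\tau\big(y+\tfrac j2\mathbf 1,j\ell\big)(1-\cos j\vartheta)\dd\tau .
\]
Each layer is invariant under reflections and permutations of the first $d-1$
coordinates. Hence $\mathcal D$ is diagonal, and its first $d-1$ diagonal entries
coincide. As $\Delta p_\tau=\partial_\tau p_\tau$, we also have Kohn's sum rule
\begin{equation}\label{eq:trace}
 \operatorname{tr}\mathcal D
 =\Big[\sum_{z\in\Lambda}p_\tau(z)\big(1-\cos(2\pi\xi z_d)\big)
 \Big]_{\tau=0}^{\tau=\infty}=1,
\end{equation}
where the value at infinity follows from Poisson summation.

It remains to compute $\mathcal D_{11}$. We apply Poisson summation in $y$, with
dual variable $q\in\Z^{d-1}$. The derivative $\partial_1^2$ produces the factor
$-4\pi^2q_1^2$, and the shift produces $(-1)^{jq\cdot\mathbf 1}$. For $q\ne0$,
\[
 \int_0^\infty e^{-4\pi^2\tau|q|^2}
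 \frac{e^{-j^2\ell^2/(4\tau)}}{\sqrt{4\pi\tau}}\dd\tau
 =\frac{e^{-2\pi\ell|j||q|}}{4\pi|q|},
\]
so all series converge absolutely. By symmetry, $q_1^2$ can be replaced by
$|q|^2/(d-1)$. With $\eta_q=(-1)^{q\cdot\mathbf 1}e^{-2\pi\ell|q|}$, we obtain
\[
 \mathcal D_{11}=-\frac{2\pi\ell}{d-1}\sum_{q\ne0}|q|
 \sum_{j=1}^\infty\eta_q^j(1-\cos j\vartheta)
 =\frac{2\pi\ell}{d-1}(1-\cos\vartheta)\,s(\vartheta),
\]
where summation of the geometric series gives
\[
 s(\vartheta)=-\sum_{q\ne0}
 \frac{|q|\,\eta_q(1+\eta_q)}{(1-\eta_q)(1-2\eta_q\cos\vartheta+\eta_q^2)} .
\]
Whatever the sign of $\eta_q$, its contribution to $s(\vartheta)$ is a decreasing
function of $\cos\vartheta$. Thus $s(0)\le s(\vartheta)\le s(\pi)$. In view of
\eqref{eq:trace} and $1-\cos\vartheta\ge2\vartheta^2/\pi^2$, the lower bound in
Proposition~\ref{prop:stable} follows from the two conditions
\begin{equation}\label{eq:conditions}
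 s(0)>0,\qquad 4\pi\ell\,s(\pi)<1 .
\end{equation}
The shear modulus is
\[
 \mu_\ell=\frac{\pi\ell^{3-2/d}}{d-1}\,s(0).
\]

\subsection{Verification of stability}

As $\ell\to\infty$, the $2(d-1)$ vectors with $|q|=1$ dominate, and both $s(0)$
and $s(\pi)$ equal $2(d-1)e^{-2\pi\ell}(1+o(1))$. Hence \eqref{eq:conditions}
holds for large $\ell$, and $\mu_\ell\to0$.

Now let $d=3$ and $\ell=1/2$. Up to scaling, the lattice is the union of $\Z^3$
and $\Z^3+(\frac12,\frac12,\frac12)$. For $\vartheta=\pi$, the factor
$1-\cos j\vartheta$ is constant on each of these two sets. Thus $\mathcal D$ is
invariant under all permutations of the coordinates, and $\mathcal D=I/3$ by
\eqref{eq:trace}. This gives $4\pi\ell\,s(\pi)=2\mathcal D_{11}=2/3$.

In the series for $s(0)$, the terms with odd $q_1+q_2$ are positive. The four
vectors with $|q|=1$ contribute
\[
 \frac{4e^{-\pi}(1-e^{-\pi})}{(1+e^{-\pi})^3}>0.145 .
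\]
The terms with even $q_1+q_2$ are negative. The four vectors with $|q|=\sqrt2$
contribute, in absolute value,
\[
 \frac{4\sqrt2\,e^{-\sqrt2\pi}(1+e^{-\sqrt2\pi})}{(1-e^{-\sqrt2\pi})^3}<0.070 .
\]
For each integer $r\ge2$, there are $4r$ even vectors with
$\max\{|q_1|,|q_2|\}=r$. They satisfy $|q|e^{-\pi|q|}\le re^{-\pi r}$ and
$(1+\eta_q)/(1-\eta_q)^3\le1.01$. In absolute value, they thus contribute at most
\[
 1.01\sum_{r=2}^\infty4r^2e^{-\pi r}<0.034 .
\]
Hence $s(0)>0.04$, which proves \eqref{eq:conditions} and with it
Proposition~\ref{prop:stable}. \qed

\end{document}
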